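\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thr}{Theorem}[section]
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{rmr}[thr]{Remark}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}\newcommand{\fG}{\mathfrak G}
\newcommand{\fM}{\mathfrak M}\newcommand{\fS}{\mathfrak S}\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\la}{\lambda}\newcommand{\eps}{\varepsilon}\newcommand{\tH}{\widetilde H}
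\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\ks}{ks}

\begin{document}
\title[ADHM recursion formula]{A proof of the motivic ADHM recursion formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the asymptotic motivic ADHM invariants of a curve and prove the motivic version of the recursion formula of Chuang, Diaconescu, and Pan. This makes Mozgovoy's description of the motivic Higgs sheaf invariants unconditional and gives the motives of twisted Higgs moduli spaces in all ranks. The formulas for the invariants hold for a twisting line bundle of any degree, and they hold already in the Grothendieck ring of stacks.
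\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to remove the hypotheses from the main theorem of Mozgovoy \cite{Moz}. Let $X$ be a smooth connected complex projective curve of genus $g$, with motivic zeta-function $Z_X$, and let $L$ be a line bundle of degree $2g-2+p$. For $p\ge0$, \cite[Theorem 4.6]{Moz} determines the motivic Donaldson-Thomas invariants of $L$-twisted Higgs sheaves under three assumptions. The first is that certain explicit series $H_r^{(p)}(t)$ are polynomials. The second \cite[Conj.~4]{Moz} is that the asymptotic ADHM invariants have the generating series
\begin{equation}\label{eq:intro}
A_{+\infty}=\sum_\la T^{|\la|}\prod_{x\in\la}(-t^{a-l}\bL^a)^p\,t^{(1-g)(2l+1)}Z_X(t^h\bL^a).
\end{equation}
The third \cite[Conj.~6]{Moz} is the motivic form of the recursion formula of Chuang, Diaconescu, and Pan \cite{CDP}. Polynomiality is now known by the work of Mellit \cite{Mel1} and of Mozgovoy and O'Gorman \cite{MO}. We prove the other two assumptions, and with them the conclusion \cite[Conj.~5]{Moz} (see Theorem \ref{main}). The formula for the motives of twisted Higgs moduli spaces \cite[Conj.~3]{Moz} follows (see Corollary \ref{crl:higgs}).

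The result is stronger than conjectured in two respects. First, $p$ can be any integer. Second, the conjectures were stated in a completed Grothendieck ring of Chow motives, while we prove them in the Grothendieck ring of varieties with only $\bL$ and $\bL^n-1$ inverted. We neither complete this ring nor impose the $\la$-ring relations on it. Our proof does use these denominators, and we make no claim about $K_0(\Var_\bC)$ itself. For Chow motives we obtain an isomorphism, rather than an equality of classes (see Corollary \ref{crl:chow}).

The existence of the invariants was only postulated in \cite{CDP,Moz}. We define them by motivic vanishing cycles, integrated over the locus where the Higgs field with values in $K_X\otimes L^{-1}$ is nilpotent. For $p>0$ this locus is the whole moduli space. For $L=K_X$ the restriction is needed for the conjectures to hold even in rank one. The normalizations are compared with those of \cite{Moz} in Remark \ref{rmr:norm}.

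The main step is the proof of \eqref{eq:intro}. Torus localization reduces it to a computation on moduli spaces of graded ADHM sheaves, one family for every partition. These spaces are singular in general. We show that adding a box to the partition acts on their generating series by a simple reflection and multiplies it by one zeta-function (Propositions \ref{prp:refl} and \ref{prp:hook}). This is a version for bundles on a curve of the reflection functors of quiver varieties \cite{Nak2}. The recursion formula is then proved by wall-crossing and duality, following the pattern of \cite{Bri,Moz2,Toda}. Both localization and wall-crossing rest on the integral identity of Kontsevich and Soibelman \cite{KS}, proved by L\^e \cite{Le} and by Nicaise and Payne \cite{NP}.

Let us describe what was known. Higgs bundles over finite fields were counted by Schiffmann \cite{Sch} and by Mozgovoy and Schiffmann \cite{MS}. Their formulas were brought to the conjectured form by Mellit \cite{Mel2} for $L=K_X$ and in \cite{MO} for $p>0$. Mellit also reports an announcement by Maulik and Pixton of a proof of his theorem along the lines suggested by physics. For $L=K_X$ the motivic classes of Higgs stacks were computed in the completed ring by Fedorov, A.~Soibelman, and Y.~Soibelman \cite{FSS}, and Mellit's form of the answer holds in its universal $\la$-ring quotient \cite{FSS2,Li}. For $p>0$ the motivic formula was verified in ranks at most $3$, for a finite range of $g$ and $p$ \cite{AO,SAP}. These works do not treat the ADHM invariants. The series \eqref{eq:intro} was known for the resolved conifold \cite{MMNS}. Its $K$-theoretic counterpart was computed for all local curves by Monavari \cite{Mon}, and a $K$-theoretic hook product for graded quasimaps from $\mathbb P^1$ is due to Dinkins and Smirnov \cite{DS}. Of the results in this paragraph we use only the polynomiality statement of \cite{MO}.

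\section{Preliminaries}
\subsection{Partitions}
We identify a partition $\la$ with its set of boxes $x=(i,j)$, $1\le j\le\la_i$. We write $a=\la_i-j$, $l=\la'_j-i$, $h=a+l+1$ for the arm, leg, and hook lengths of $x$. The content of $x$ is $j-i$, and $r_k=r_k(\la)$ is the number of boxes of content $k$. In the lattice with basis $(e_k)_{k\in\bZ}$ we define the hook vector
$$\beta(x)=e_{j-i-l}+\dots+e_{j-i+a}.$$
The reflection $\sigma_m$ of this lattice replaces the coordinate $n_m$ of a vector $n$ by $n_{m-1}+n_{m+1}-n_m$.

\begin{lmm}\label{lmm:part}
\begin{enumerate}
\item Let $\la$ be obtained from $\kappa$ by adding a box of content $m$. Then $\kappa$ has no removable box of content $m$, and $r_{m-1}+r_{m+1}+\delta_{m0}=2r_m(\kappa)+1$. The hook vectors of $\la$ are $e_m$ and the images under $\sigma_m$ of those of $\kappa$.
\item The linear form $c_\la(n)=\sum_k(r_{k+1}-r_{k-1}+\sgn k)n_k$ takes the value $a-l$ on $\beta(x)$, for every $x\in\la$.
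\end{enumerate}
\end{lmm}
\begin{proof}
For $b\in\bZ+\frac12$ put $\tau_b=2(r_{b+1/2}-r_{b-1/2})+\sgn b$. This sequence records the boundary path of $\la$: it equals $1$ at the points $j-\la_j'-\frac12$ and $-1$ at the remaining points $\la_i-i+\frac12$. The boxes correspond to the pairs $b<b'$ with $\tau_b=1$, $\tau_{b'}=-1$, and $\beta(x)=\sum_{b<k<b'}e_k$. Strictly between $b$ and $b'$ the value $1$ occurs $a$ times and the value $-1$ occurs $l$ times. As $c_\la(e_k)=\frac12(\tau_{k-1/2}+\tau_{k+1/2})$, we get (2). Adding a box of content $m$ changes $(\tau_{m-1/2},\tau_{m+1/2})$ from $(-1,1)$ to $(1,-1)$, and $\sigma_m$ acts on the vectors $\sum_{b<k<b'}e_k$ by transposing $m\pm\frac12$. This gives (1).
\end{proof}

\subsection{\texorpdfstring{$\la$}{lambda}-Rings}
Put $\bL=y^2$. Let $\Lambda\subset\bZ[y^{\pm1},\alpha_1^{\pm1},\dots,\alpha_g^{\pm1}]$ be the subring invariant under the permutations of the $\alpha_i$ and the substitutions $\alpha_i\mapsto\bL/\alpha_i$. Define
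$$Z(t)=\sum_{n\ge0}Z_nt^n=\frac{\prod_i(1-\alpha_it)(1-\bL\alpha_i^{-1}t)}{(1-t)(1-\bL t)}.$$
The ring $\Lambda$ is freely generated over $\bZ[y^{\pm1}]$ by the elementary symmetric functions of the $\alpha_i+\bL/\alpha_i$, hence also by $Z_1,\dots,Z_g$. Both $\Lambda$ and $\Lambda'=\Lambda[(\bL^n-1)^{-1}:n\ge1]$ are $\la$-rings. The Adams operations raise $y,\alpha_i$ and the formal variables $t,T$ to powers. The plethystic operations $\Exp$ and $\Log$ will always be computed over $\Lambda'$.

Fix $p\in\bZ$. Following \cite{Moz}, but omitting $p$ from the notation, we set
\begin{gather}
\cH_\la(t)=\prod_{x\in\la}(-t^{a-l}\bL^a)^p\,t^{(1-g)(2l+1)}Z(t^h\bL^a),\notag\\
\sum_\la\cH_\la(t)T^{|\la|}=\Exp\Big(\frac{t}{(1-t)(1-\bL t)}\sum_{r\ge1}\tH_r(t)T^r\Big),\label{eq:H}\\
H_r(t)=(-1)^{pr}t^{(g-1)r^2+p\binom r2+1}\tH_r(t).\notag
\end{gather}

\begin{prp}\label{prp:poly}
For any $p\in\bZ$ we have $\tH_r\in\Lambda[t^{\pm1}]$ and $\tH_r(1/\bL t)=\tH_r(t)$.
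\end{prp}
\begin{proof}
In the variables $q_1=\bL t$, $q_2=t^{-1}$ we have
$$\cH_\la=\prod_{x\in\la}(-q_1^aq_2^l)^p\,
\frac{\prod_i(q_1^a-\alpha_i^{-1}q_2^{l+1})(q_1^{a+1}-\alpha_iq_2^l)}{(q_1^a-q_2^{l+1})(q_1^{a+1}-q_2^l)}$$
and $\sum_r\tH_rT^r=(q_1-1)(1-q_2)\Log\sum_\la\cH_\la T^{|\la|}$. For $p>0$ the coefficients of this series lie in $\bZ[q_1,q_2,\alpha_i^{\pm1}]$ by \cite[Theorem 1.1]{MO}. As a function of $p$, the element $\tH_r$ is a finite sum $\sum_mc_mm^p$, where the $m$ are signed monomials in $q_1,q_2$ and the $c_m$ are rational functions independent of $p$. So it satisfies a linear recurrence with characteristic polynomial $\prod_m(x-m)$, whose constant term is a unit of $\Lambda[t^{\pm1}]$. Descending induction on $p$ gives the first claim. The substitution $t\mapsto1/\bL t$ exchanges $q_1$ with $q_2$ and $\cH_\la$ with $\cH_{\la'}$, which gives the second.
\end{proof}

\subsection{Ring of motives}
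Let
$$\cK=K_0(\Var_\bC)[\bL^{-1},(\bL^n-1)^{-1}:n\ge1],\qquad\bL=[\bA^1],$$
be the Grothendieck ring of stacks, and let $\cK[y]$ be obtained by adjoining a formal square root of $\bL$. Let $Z_X(t)=\sum_n[S^nX]t^n$. By \cite{Kap}, the series $P(t)=(1-t)(1-\bL t)Z_X(t)$ is a polynomial satisfying $P(t)=\bL^gt^{2g}P(1/\bL t)$. Therefore the ring homomorphism
$$\Lambda'\to\cK[y],\qquad Z_n\mapsto[S^nX]\quad(1\le n\le g),$$
takes $Z(t)$ to $Z_X(t)$. We apply it without further mention. Its composition with the map to the completed ring of Chow motives $\cV$ of \cite{Moz} is a homomorphism of $\la$-rings. Indeed, $\Lambda$ is generated as a $\la$-ring by $y^{\pm1}$ and $Z_1$, and the symmetric powers $Z_n$ of $Z_1$ are sent to those of $[X]$. So in $\cV$ our $H_r(t)$ becomes the series $H_r^{(p)}(t)$ of \cite{Moz}.

Let $\cR$ be the analogue of $\cK[y]$ for varieties with a good $\hat\mu$-action, with the convolution product \cite{DL,GLM}. It contains $\cK[y]$, since forgetting the action is a linear retraction. A motivic function on a variety or a stack is an element of the relative version of $\cR$. Such functions can be pulled back and integrated along fibres. By spreading out, they are determined by their values at points over all field extensions of $\bC$. All our stacks are locally of the form $[U/\GL_N]$. A function on such a quotient is determined by its pullback to $U$, and its integral is $[\GL_N]^{-1}$ times the integral over $U$.

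\subsection{Vanishing cycles}
Let $f$ be a regular function on a smooth variety $U$, with motivic nearby fibre $\mathcal S_f$ \cite{DL}. We define the motivic function $\nu_f$ to be $(-y)^{-\dim U}(1-\mathcal S_f)$ on $f^{-1}(0)$ and zero elsewhere. We use the following known properties.
\begin{enumerate}
\item[(V1)] The function $\nu_f$ is supported on $\Crit f$, and $\nu_0=(-y)^{-\dim U}$. If $\pi$ is smooth of relative dimension $n$, then $\nu_{f\pi}=(-y)^{-n}\pi^*\nu_f$ \cite{Bit,DL}.
\item[(V2)] We have $\nu_{f_1\oplus f_2}=\nu_{f_1}\nu_{f_2}$ on $f_1^{-1}(0)\times f_2^{-1}(0)$ \cite{DL,GLM}. For the function $uv$ on $\bA^2$ we have $\nu_{uv}(0)=1$.
\item[(V3)] There is a $K_0(\Var_\bC)$-linear map on $K_0(\Var/U)$ that takes $[\pi:Q\to U]$ to $(-y)^{\dim Q}\pi_!\nu_{f\pi}$ whenever $Q$ is smooth of pure dimension and $\pi$ is proper \cite{Bit}, \cite[Theorem 3.9]{GLM}.
\item[(V4)] Let $N=N_+\oplus N_0\oplus N_-$ be a representation of $\bG_m$ over a field containing $\bC$, decomposed by the signs of the weights. If $f$ is an invariant polynomial with $f(0)=0$, then $\int_{N_+}\nu_f=(-y)^{\dim N_+-\dim N_-}\nu_{f|N_0}(0)$ \cite[\S4]{NP}.
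\end{enumerate}
By (V1) the definition extends to smooth quotient stacks: the pullback of $\nu_f$ from $[U/\GL_N]$ to $U$ is $(-y)^{N^2}\nu_{f|U}$.

\begin{lmm}\label{lmm:elim}
Let $f$ be a function on a smooth variety or stack $U$. Let $\sigma$ be a section of a vector bundle $\cB$, transverse to zero, with zero locus $U'$. Consider $\tilde f=f+\langle\sigma,\xi\rangle$ on the total space of $\cB^\vee$. Then the projection induces an isomorphism $\Crit\tilde f\to\Crit(f|U')$ which identifies $\nu_{\tilde f}$ with $\nu_{f|U'}$.
\end{lmm}
\begin{proof}
The critical locus is given by $\sigma=0$ and $df+\langle d\sigma,\xi\rangle=0$, which proves the first claim. The second is local, so let $U$ be a variety with \'etale coordinates $(\sigma,\sigma'):U\to\bA^m\times\bA^n$. Replacing $U$ by an open neighbourhood of the diagonal copy of $U'$ in $U\times_{\bA^n}U'$, we get a retraction $\rho:U\to U'$ with $(\rho,\sigma)$ \'etale. Write $f=f\rho+\sum\sigma_jf_j$. Then $\tilde f$ is the pullback of $f|U'+\sum u_jv_j$ under the \'etale map $(\rho,\sigma_j,\xi_j+f_j)$. Now apply (V1) and (V2).
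\end{proof}

We refer to the passage from $\tilde f$ to $f|U'$ as eliminating $\xi$.

\begin{lmm}\label{lmm:loc}
Let $\bG_m$ act on a smooth variety $U$ with fixed locus $U^0$, and let $f$ be invariant. Let $U_o^+$ be the set of points attracted to $o\in U^0$, and let $d_\pm$ be the numbers of positive and negative weights of $T_oU$. Then
$$\int_{U^+_o}\nu_f=(-y)^{d_+-d_-}\nu_{f|U^0}(o).$$
\end{lmm}
\begin{proof}
We extend scalars to the field of definition of $o$. Both sides vanish unless $f(o)=0$ and $df(o)=0$. By Sumihiro's theorem we can assume that $U$ is closed in a representation $N$ and $o=0$. Choose homogeneous polynomials $\sigma_1,\dots,\sigma_m$ that cut out $U$ transversally on an invariant neighbourhood of $0$. Extend $f$ to an invariant polynomial on $N$. Subtracting a linear combination of the $\sigma_j$ of weight zero, we can keep $df(0)=0$. The polynomial $\tilde f=f+\sum\sigma_j\xi_j$ on $N\times\bA^m$ is invariant if $\xi_j$ has the weight opposite to that of $\sigma_j$. By Lemma \ref{lmm:elim}, applied also to the fixed loci, replacing $(U,f)$ by $(N\times\bA^m,\tilde f)$ changes neither side of the formula. It remains to apply (V4).
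\end{proof}

\section{ADHM invariants}
\subsection{ADHM bundles}
Let $L$ be any line bundle on $X$ and let $p=\deg L-(2g-2)$. Put $K=K_X$, $L_1=K\otimes L^{-1}$, and $L_2=L$. An ADHM bundle consists of a vector bundle $E$, a vector space $V$, and morphisms
$$\Phi_i:E\to E\otimes L_i,\qquad\psi:V\otimes O_X\to E,\qquad\phi:E\to V\otimes K$$
with $[\Phi_1,\Phi_2]+\psi\phi=0$. We consider only $V=0$ (unframed bundles) and $V=\bC$ (framed bundles), and isomorphisms are the identity on $V$. The slope of $E$ is $\chi(E)/\rk E$. It defines semistability of unframed bundles. A subbundle $E'\subset E$ invariant under $\Phi_1,\Phi_2$ is an unframed subbundle if $\phi(E')=0$. It defines an unframed quotient $E/E'$ if $\im\psi\subset E'$.

A framed bundle is called cyclic if it has no nonzero unframed quotient, that is, if $\psi$ generates its generic fibre under $\Phi_1,\Phi_2$. In this case $\phi=0$ \cite[Chapter 2]{Nak}. The cyclic bundles are the points of the asymptotic moduli spaces $\cM_{+\infty}(L,r,d,1)$ of \cite{Moz}, and they correspond to stable pairs on the total space of $L_1\oplus L_2$ \cite{Dia}.

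\begin{lmm}\label{lmm:bound}
Fix $r$ and $\mu\in\bR$. Consider the ADHM bundles of rank $r$ whose nonzero unframed quotients all have slope at least $\mu$. Then $\chi(E)$ is bounded below, and those with given $\chi(E)$ form a bounded family.
\end{lmm}
\begin{proof}
Let $e=\max(0,\deg L_1,\deg L_2)$. It suffices to show that the Harder-Narasimhan slopes of the vector bundle $E$ are at least $\min(\mu,1-g)-re$. Suppose not. Let $E/E'$ correspond to the longest final string of slopes with consecutive differences at most $e$. Then $E'$ is invariant, and all slopes of $E/E'$ are less than $\min(\mu,1-g)$. So $H^0(E/E')=0$, and $E/E'$ is an unframed quotient of slope less than $\mu$, a contradiction.
\end{proof}

\subsection{Virtual classes}\label{sec:vir}
Let $\fB$ be a smooth stack and let $\cW$ be a vector bundle on $\fB\times X$. Let $\fZ(\cW)$ be the stack of triples
$$(b,u,v),\qquad b\in\fB,\quad u\in H^0(\cW_b),\quad v\in H^0(\cW_b^\vee\otimes K)=H^1(\cW_b)^\vee.$$
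Over an open substack of finite type, represent the derived direct image of $\cW$ by a complex of vector bundles $\partial:\cA\to\cB$. For example, take $H^0(\cW_b(D))\to H^0(\cW_b(D)|_D)$ for a sufficiently large divisor $D$. On the total space $\fU$ of $\cA\oplus\cB^\vee$ consider the function
$$f(u,v)=\langle\partial u,v\rangle.$$
We call $(\fU,f)$ a chart for $\cW$. The derivatives of $f$ along the fibres vanish exactly on $\fZ(\cW)$. At a point of $\fZ(\cW)$ the derivative along a tangent vector $\tau$ to $\fB$ is
\begin{equation}\label{eq:df}
\langle\ks(\tau)u,v\rangle,
\end{equation}
where $\ks(\tau)\in H^1(\End\cW_b)$ is the Kodaira-Spencer class, because $\ks(\tau)u$ is the obstruction to deforming $u$.

Zariski locally on an atlas, any two choices of the complex become isomorphic after adding copies of $\mathrm{id}:O\to O$. So by (V2) the $\nu_f$ define a motivic function $\nu$ on $\fZ(\cW)$ that is independent of the chart. It is multiplicative for external direct sums. It also has the following property.
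\begin{enumerate}
\item[(S)] The function $\nu$ does not change if a direct summand $\cW'$ of $\cW$ is replaced by $\cW'^\vee\otimes K$, and the corresponding components $(u',v')$ by $(-v',u')$.
\end{enumerate}
Indeed, by Serre duality we can use the dual complex for the new summand, and this gives the same chart.

Now let $\fB=\Bun_{r,d}$, with universal bundle $E$, and put
$$\cW=\End E\otimes L_2\ \oplus\ \Hom(V\otimes O_X,E),\qquad u=(\Phi_2,\psi),\quad v=(-\Phi_1,\phi).$$
Here and below $\Hom$ and $\End$ denote sheaves. The expression \eqref{eq:df} is the pairing of $\tau\in H^1(\End E)$ with $[\Phi_1,\Phi_2]+\psi\phi$. Therefore $\Crit f$ is the stack of ADHM bundles, and $\nu$ is a motivic function on it.

\begin{rmr}
These charts present the stack of ADHM bundles as the $(-1)$-shifted cotangent stack of the derived stack of triples $(E,\Phi_2,\psi)$. The function $\nu$ is a lift to $\cR$ of the motivic Behrend function of \cite{BBBBJ} for the canonical orientation of a cotangent stack, with $-y$ in place of their $\bL^{1/2}$.
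\end{rmr}

\subsection{Generating series}
For $\gamma=(r,d)$ put $\chi=d+(1-g)r$. Let $\fM_{+\infty,\gamma}$ be the stack of cyclic bundles of type $\gamma$, and let $\fM_\gamma$ be the stack of semistable unframed bundles of type $\gamma$. In both cases we require that $\Phi_1$ be nilpotent. This is automatic if $p>0$, since then $H^0(L_1^n)=0$ for all $n>0$. Put $s=ty$ and define
\begin{align*}
A_{+\infty}&=\sum_\gamma(-s)^\chi(y^{-p}T)^r\int_{\fM_{+\infty,\gamma}}\nu,\\
B_\mu&=1+\sum_{r>0,\ \chi/r=\mu}s^\chi(y^{-p}T)^r\int_{\fM_\gamma}\nu,\qquad\mu\in\bR.
\end{align*}
For $I=(\mu,\infty)$ or $I=[\mu,\infty)$, written in subscripts as $>\mu$ and $\ge\mu$, we put
$$C_\eta=\frac{B_\eta(ys,T)}{B_\eta(s/y,T)},\qquad B_I=\prod_{\eta\in I}B_\eta,\qquad C_I=\prod_{\eta\in I}C_\eta.$$
By Lemma \ref{lmm:bound} all these series are well-defined elements of $\cR(\!(s)\!)[\![T]\!]$.

\subsection{Main results}

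\begin{thr}\label{main}
For any line bundle $L$, the series $A_{+\infty}$ and $B_\mu$ have coefficients in $\cK[y]$, and the following statements hold.
\begin{enumerate}
\item The asymptotic ADHM invariants are given by $A_{+\infty}=\sum_\la\cH_\la(t)T^{|\la|}$.
\item For any $\mu\in\bR$ we have
\begin{equation}\label{eq:rec}
A_{+\infty}C_{>\mu}^{-1}=(A_{+\infty}C_{\ge-\mu}^{-1})(s^{-1}),
\end{equation}
and the coefficient of each $T^r$ on both sides is a Laurent polynomial in $s$.
\item For any $\mu\in\bR$ we have
\begin{equation}\label{eq:B}
B_\mu=\Exp\Big(\frac1{\bL-1}\sum_{r>0,\ \chi/r=\mu}(-1)^{pr}H_r(1)s^\chi T^r\Big).
\end{equation}
\end{enumerate}
\end{thr}

Passing to $\cV$, we obtain Conjectures 4, 6, and 5 of \cite{Moz}. In particular, the Higgs sheaf invariants $\Omega_{(r,d)}\in\cV$ are equal to $(-1)^{pr}H_r(1)$ for every $d$, coprime to $r$ or not.

\begin{crl}\label{crl:higgs}
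Let $\cM(L,r,d)$ be the moduli space of semistable $L$-twisted Higgs bundles of coprime rank $r$ and degree $d$. Then we have in $\cK$
$$[\cM(L,r,d)]=\bL^{N}H_r(1),\qquad
N=\begin{cases}(g-1)r^2+p\binom{r+1}2&\text{if }p>0,\\(g-1)r^2+1&\text{if }L=K.\end{cases}$$
\end{crl}

Write $\bL^NH_r(1)=P_+-P_-$, where $P_\pm$ are polynomials in $\bL^{\pm1},Z_1,\dots,Z_g$ with nonnegative coefficients. Substituting the Lefschetz motive and the motives of the $S^nX$, we obtain Chow motives $P_\pm(X)$ with rational coefficients.

\begin{crl}\label{crl:chow}
In the situation of Corollary \ref{crl:higgs}, let $g\ge2$. Then the compactly supported motive $M^c$ of $\cM(L,r,d)$ satisfies $M^c\oplus P_-(X)\simeq P_+(X)$.
\end{crl}

\begin{rmr}\label{rmr:norm}
The factors $(-1)^\chi$ and $y^{-pr}$ in our series only rescale the variables. Like the nilpotency condition, they are dictated by the rank one case, see Section \ref{sec:rank1}. For $p>0$ the exponent $N$ agrees with \cite{MO}. It corrects the exponent $(g-1)r^2+p\binom r2+1$ that appears in Conjectures 3 and 5 of the first version of \cite{Moz}.
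\end{rmr}

\section{Asymptotic ADHM invariants}
In this section we prove the first part of Theorem \ref{main}.

\subsection{Filtrations}
Fix $\eps\in\{0,1\}$. We will use $\eps=1$ for localization and $\eps=0$ for wall-crossing. An $\eps$-filtered ADHM bundle is an ADHM bundle with a finite decreasing filtration by subbundles $E_{\ge k}$, $k\in\bZ$, such that
$$\Phi_1E_{\ge k}\subset E_{\ge k+\eps}\otimes L_1,\quad\Phi_2E_{\ge k}\subset E_{\ge k-\eps}\otimes L_2,\quad\im\psi\subset E_{\ge0},\quad\phi E_{\ge1}=0.$$
We define $\eps$-graded ADHM bundles $E=\bigoplus E_k$ similarly, with $V$ in degree zero. A grading of $E$ induces the grading
$$\cW_n=(\End E)_{n-\eps}\otimes L_2\ \oplus\ \Hom(V\otimes O_X,E_n).$$
The $\eps$-graded bundles form the critical locus of a chart for $\cW_0$ over $\prod_k\Bun_{r_k,d_k}$. We denote the resulting motivic function by $\nu^0$. Define the index
$$\iota=\sum_n\sgn(n)\big(\chi(\cW_n)-\chi((\End E)_n)\big).$$
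It depends only on the ranks $r_k$ and the degrees $d_k$ of the $E_k$.

The next statement is a version of the integral identity of Bu \cite{Bu}. We prove it directly, in order to have it in the ring $\cR$ and with our orientations.

\begin{prp}\label{prp:filt}
Let $\fG$ be a bounded constructible family of $\eps$-graded ADHM bundles with fixed $r_k,d_k$. Let $\gr^{-1}\fG$ be the stack of $\eps$-filtered bundles whose associated graded lies in $\fG$. Then
$$\int_{\gr^{-1}\fG}\nu=(-y)^\iota\int_\fG\nu^0.$$
\end{prp}
\begin{proof}
Choose $n$ such that all bundles $E_k(n)$ occurring in $\fG$ are globally generated with $H^1=0$. Let $R$ be the smooth open subscheme of a Quot scheme that parametrizes bundles $E$ with the same two properties, together with a basis $\bC^N\simeq H^0(E(n))$. Grade $\bC^N$ so that its piece of degree $k$ has dimension $\chi(E_k(n))$. Let $M\subset P\subset\GL_N$ be the groups preserving this grading and the filtration $\bC^N_{\ge k}$, respectively. Let $(U,f)$ be the chart for $\cW$ over $R$ given by a large divisor $D$. Let $\bG_m$ act on $U$ through the grading of $\bC^N$ and with weight $\eps$ on $L_2$. The function $f$ is invariant.

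The limit of a quotient $\bC^N\otimes O_X(-n)\to E$ is the associated graded of the induced filtration of $E$. So the fixed points of $R$ are the graded bundles with a graded basis, and the points attracted to them are the filtered bundles with a filtered basis. Over the former, the fixed locus of $U$ is $\cA_0\oplus\cB_0^\vee$, which is a chart for $\cW_0$. Over the latter, a point $(u,v)$ has a limit exactly when $u\in\cA_{\ge0}$ and $v$ annihilates $\cB_{\ge1}$. For a critical point this means that $u\in H^0(\cW_{\ge0})$ and that $v$ vanishes on $\cW_{\ge1}$, which are the conditions defining an $\eps$-filtered bundle. Thus $\fG=[G^0/M]$ and $\gr^{-1}\fG=[G^+/P]$, where $G^0\subset U^0$ and $G^+$ is the set of critical points attracted to $G^0$.

Since $[P]=y^{N^2-\dim M}[M]$, where the exponent is even, Lemma \ref{lmm:loc} gives
$$\frac{(-y)^{N^2}}{[P]}\int_{G^+}\nu_f=(-y)^{d_+-d_-}\frac{(-y)^{\dim M}}{[M]}\int_{G^0}\nu_{f|U^0}.$$
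The tangent space of $U$ at a fixed point has the character $\mathfrak{gl}_N-R\Gamma(\End E)+\cA+\cB^\vee$. The weights of $\mathfrak{gl}_N$ are symmetric, and $\rk\cA_n-\rk\cB_n=\chi(\cW_n)$. Hence $d_+-d_-=\iota$.
\end{proof}

\subsection{Reflections}
Let $\fB$ be a smooth stack. Let $\cW'$ and $W$ be vector bundles on $\fB\times X$, where $W$ has rank $2k+1$ and fibrewise degree $w$. Over $\fB\times\Bun_{n,e}$ consider
$$\cW=\cW'\oplus\Hom(W,E).$$
A point of $\fZ(\cW)$ is a tuple $(\zeta,E,u,v)$ with $\zeta\in\fZ(\cW')$, $u:W\to E$, and $v:E\to W\otimes K$. Let $\pi$ send it to the pair $(\zeta,\theta)$, where $\theta=vu:W\to W\otimes K$. We define two motivic functions on the stack of such pairs:
\begin{itemize}
\item $\Theta_e^+$ is the pushforward under $\pi$ of $\nu$, restricted to the locus where $n=k+1$ and $u$ is generically surjective;
\item $\Theta_e^-$ is the pushforward under $\pi$ of $\nu$, restricted to the locus where $n=k$ and $v$ is injective.
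\end{itemize}

\begin{prp}\label{prp:refl}
We have the locally finite sum
$$\Theta^+_e=\sum_{j\ge0}(-y)^{-j}[S^jX]\,\Theta^-_{w+k(2g-2)-e+j}.$$
\end{prp}
\begin{proof}
We first write both functions as proper pushforwards to one variety. The claim can be checked at each point. So we can assume that $\fB$ is a variety and that $W$ is classified by a map $\omega:\fB\to R$, where $R$ is a variety smooth over $\Bun_{2k+1,w}$ with \'etale coordinates $\rho:R\to\bA^N$. Let $(S,f')$ be a chart for $\cW'$. We denote the induced map $S\to R$ also by $\omega$. On a suitable open neighbourhood $S'\subset S\times R$ of the graph of $\omega$, the function $\sigma(\zeta,b)=\rho(b)-\rho(\omega(\zeta))$ cuts out this graph transversally. Put
$$Y=S'\times\bA^N,\qquad F=f'+\langle\sigma,\xi\rangle.$$
Let $(\fU,f)$ be a chart for $\Hom(W,E)$ over a sufficiently large open part of $R\times\Bun_{n,e}$. We apply Lemma \ref{lmm:elim} to the function $F+f$ on $Y\times_R\fU$ in two ways.

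First, eliminating $\xi$ gives $(S\times_R\fU,f'+f)$, which is a chart for $\cW$. To find $\xi$ at a critical point, differentiate along $R$. By \eqref{eq:df}, the covector $\langle d\rho,\xi\rangle$ is, up to a universal sign, the image of $\theta=vu$ under the injection $H^0(\End W\otimes K)\to T^*R$. Thus $\xi=\xi(\theta)$ for an injective linear map that does not depend on $n$ and $e$. It follows that $\Theta^\pm_e(\zeta,\theta)$ is the integral of $\nu_{F+f}$ over the corresponding locus in the fibre above $(\zeta,\omega(\zeta),\xi(\theta))\in Y$.

Second, we have $f=\langle\partial u,v\rangle$. By \eqref{eq:df}, if the section $\partial u$ is not transverse at one of its zeros over $R\times\Bun_{n,e}$, then there is a nonzero morphism $v$ with $vu=0$. This is impossible when $u$ is generically surjective. On this locus we can therefore eliminate $v$, and we are left with $F$ on $Y\times_RQ^+_e$. Here $Q_e^+$ is the relative Quot scheme of subsheaves $E^\vee\subset W^\vee$. In the same way, where $v$ is injective we eliminate $u$ and obtain $F$ on $Y\times_RQ_e^-$. Here $Q^-_e$ is the relative Quot scheme of subsheaves $E\otimes K^{-1}\subset W$. The varieties $Q_e^\pm$ are smooth, and they are projective over $R$. By Riemann-Roch,
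$$\dim Q^\pm_e-\dim R=k(k+1)(1-g)+kw-(2k+1)c,$$
where $c=w-e$ for $Q_e^+$ and $c=e-k(2g-2)$ for $Q_e^-$.

Put $e(j)=w+k(2g-2)-e+j$. Then $\dim Q_e^+-\dim Q^-_{e(j)}=(2k+1)j$. By (V3) for the function $F$ on $Y$, it now suffices to prove that
\begin{equation}\label{eq:quot}
[Q^+_e]=\sum_{j\ge0}\bL^{kj}[S^jX][Q^-_{e(j)}]\qquad\text{in }K_0(\Var/R).
\end{equation}
Let $G_c\to R$ parametrize the subbundles of $W$ of rank $k$ and degree $c$. It is empty for $c\gg0$. Over any field, the subsheaves of colength $j$ in a bundle of rank $n$ form a variety whose class $q_{n,j}$ is given by
$$\sum_jq_{n,j}t^j=\prod_{i=0}^{n-1}Z_X(\bL^it).$$
This is Bifet's formula \cite{Bif}; it follows by intersecting the subsheaf with a full flag of subbundles. Sending a point of $Q_e^+$ to $\ker u$, and a point of $Q_e^-$ to the saturation of $E\otimes K^{-1}$, we get
$$[Q_e^+]=\sum_jq_{k+1,j}[G_{c+j}],\qquad[Q_e^-]=\sum_jq_{k,j}[G_{c+j}],$$
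with $c$ as above in each case. The generating series of $q_{k+1,j}$ and $q_{k,j}$ differ by the factor $Z_X(\bL^kt)$, and \eqref{eq:quot} follows.
\end{proof}

\subsection{Graded cyclic bundles}
For the rest of this section $\eps=1$. Trivialize $L_1,L_2$ at the generic point of $X$. The generic fibre of a graded cyclic bundle is the quotient of a polynomial ring in $x_1,x_2$ by an ideal that is homogeneous for $\deg x_1=1$, $\deg x_2=-1$. Every graded piece of the polynomial ring is a free module of rank one over the polynomials in $x_1x_2$, and $x_1x_2$ is nilpotent in the quotient. So the ideal is monomial. Thus the generic fibre is the module $M_\la$ with basis $x_1^{j-1}x_2^{i-1}$, $(i,j)\in\la$, for a partition $\la$ determined by the ranks $r_k$.

The monomials $\Phi_1^{j-1}\Phi_2^{i-1}\psi$ embed the graded bundle
$$E^\la=\bigoplus_{(i,j)\in\la}L_1^{1-j}\otimes L_2^{1-i}$$
into $E$ as a subsheaf of full rank. It is itself a graded cyclic bundle, with all fibres isomorphic to $M_\la$. Let $\fG_{\la,n}$ be the stack of graded cyclic bundles of type $\la$ with $\deg E_k=\deg E_k^\la+n_k$. It is bounded, and it is empty unless $n\ge0$. Put
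$$G_\la(z)=\sum_nz^n\int_{\fG_{\la,n}}\nu^0.$$

\begin{prp}\label{prp:hook}
We have $G_\la(z)=\prod_{x\in\la}Z_X(-y^{-1}z^{\beta(x)})$.
\end{prp}
\begin{proof}
This is clear for the empty partition. Let $\la$ be obtained from $\kappa$ by adding a box of content $m$, and let $k=r_m(\kappa)$. Fix $n_i$ for $i\ne m$, and let $\fB$ parametrize the bundles $E_i$, $i\ne m$. By Lemma \ref{lmm:part} the bundle
$$W=E_{m-1}\otimes L_1^{-1}\ \oplus\ E_{m+1}\otimes L_2^{-1}\ \oplus\ O_X^{\oplus\delta_{m0}}$$
has rank $2k+1$. Apply (S) to the summand $\Hom(E_m,E_{m-1}\otimes L_2)$ of $\cW_0$. This puts us in the setting of Proposition \ref{prp:refl}, with
$$E=E_m,\qquad u=(\Phi_1,\Phi_2,\psi),\qquad v=(\Phi_2,-\Phi_1,\phi).$$
The ADHM relation in degree $m$ reads $uv=0$.

We next express cyclicity in terms of $(\zeta,\theta)$, working at the generic point of $X$. Given $(\zeta,\theta)$, let $M(\zeta,\theta)$ be obtained by placing $\im\theta$ in degree $m$, with $u=\theta$ and $v$ the inclusion. Let $\Sigma$ be the constructible set of pairs for which $\theta$ has rank $k$, and $M(\zeta,\theta)$ satisfies the ADHM relation and is cyclic. Let $M$ be the generic fibre of a graded ADHM bundle.

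Suppose that $M$ has ranks $r(\kappa)$. We claim that it is cyclic if and only if $v$ is injective and $(\zeta,vu)\in\Sigma$. In $M_\kappa$ the map $u$ is surjective. The map $v$ is injective, since its kernel is spanned by the removable boxes of content $m$. So $M_\kappa=M(\zeta,vu)$. Conversely, if $vu$ has rank $k$, then $M=M(\zeta,vu)$.

Suppose that $M$ has ranks $r(\la)$. We claim that it is cyclic if and only if $u$ is surjective and $(\zeta,vu)\in\Sigma$. When $u$ is surjective we have $M(\zeta,vu)=M/\ker v$. For $M=M_\la$ this quotient is $M_\kappa$. Conversely, if $M/\ker v$ is cyclic, then the submodule generated by $\psi$ contains $M_i$ for all $i\ne m$. So it also contains $u(W)=M_m$.

Thus the integrals of $\Theta^+$ and $\Theta^-$ over $\Sigma$ are coefficients of $G_\la$ and $G_\kappa$. To match the degrees, note that for the bundle $W$ formed from $E^\la$ the sequence
$$0\to E_m^\kappa\otimes K^{-1}\xrightarrow{\,v\,}W\xrightarrow{\,u\,}E_m^\la\to0$$
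is exact in every fibre. So the relation $e'=w+k(2g-2)-e+j$ between the degrees in Proposition \ref{prp:refl} becomes $n'_m=n_{m-1}+n_{m+1}-n_m+j$, that is, $n=\sigma_mn'+je_m$. We obtain
$$G_\la=Z_X(-y^{-1}z^{e_m})\cdot\sigma_m(G_\kappa),$$
where $\sigma_m(z^n)=z^{\sigma_mn}$. The result follows by induction from Lemma \ref{lmm:part}(1).
\end{proof}

\begin{lmm}\label{lmm:index}
For $E\in\fG_{\la,n}$ we have
\begin{align*}
\chi(E)&=\sum_kn_k+\sum_{x\in\la}\big(p(a-l)+(1-g)(2l+1)\big),\\
\iota&=c_\la(n)+\sum_{x\in\la}\big(ph+(g-1)(2l+1)\big).
\end{align*}
\end{lmm}
\begin{proof}
The first formula follows from $\sum(j-1)=\sum a$ and $\sum(i-1)=\sum l$. Up to terms that depend only on the ranks, $\iota$ equals
$$\deg(\End E)_{-1}+\sum_k\sgn(k)d_k=\sum_k(r_{k+1}-r_{k-1}+\sgn k)d_k.$$
So it remains to compute $\iota$ for $E=E^\la$. Give $L_1,L_2$ the weights $-1,1$. By Serre duality, $\iota$ is the Euler characteristic of the part of positive weight in
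$$\cW+\cW^\vee K-(1+K)\End E=E+L_1L_2E^\vee-(1-L_1)(1-L_2)EE^\vee.$$
As a Laurent polynomial in $L_1,L_2$, this is the character of the tangent space to the Hilbert scheme of the plane at $\la$. It equals $\sum_{x\in\la}(L_1^{-a}L_2^{l+1}+L_1^{a+1}L_2^{-l})$ \cite[Prop.~5.8]{Nak}. The terms of positive weight are the $L_1^{-a}L_2^{l+1}$, and $\chi(L_1^{-a}L_2^{l+1})=ph+(g-1)(2l+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $E$ be cyclic with $\Phi_1$ nilpotent. Let $E_{\ge k}$ be the subbundle generically spanned by the $\Phi_1^i\Phi_2^j\psi$ with $i-j\ge k$. This is a finite $1$-filtration, and $\gr E$ is cyclic. Conversely, let $E$ be $1$-filtered with $\gr E$ cyclic. Then $\Phi_1$ is nilpotent. By descending induction on $k$, the bundle $E_{\ge k}$ is generically spanned by the words of degree at least $k$ in $\Phi_1,\Phi_2$, applied to $\psi$. So $E$ is cyclic and its filtration is the one above.

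Therefore the stacks $\gr^{-1}\fG_{\la,n}$ decompose the stacks $\fM_{+\infty,\gamma}$, and Proposition \ref{prp:filt} gives
$$A_{+\infty}=\sum_{\la,n}(y^{-p}T)^{|\la|}\,t^\chi(-y)^{\chi+\iota}\int_{\fG_{\la,n}}\nu^0.$$
By Lemma \ref{lmm:index} the contribution of $\la$ is the product of
$$T^{|\la|}\prod_{x\in\la}y^{-p}(-y)^{p(2a+1)}t^{p(a-l)+(1-g)(2l+1)}$$
and the value of $G_\la$ at $z^n=(-ty)^{\sum n_k}(-y)^{c_\la(n)}$. By Lemma \ref{lmm:part}(2) this substitution takes $-y^{-1}z^{\beta(x)}$ to $t^h(-y)^{h+a-l-1}=t^h\bL^a$. By Proposition \ref{prp:hook} the contribution is $\cH_\la(t)T^{|\la|}$.
\end{proof}

\section{Recursion formula}
\subsection{Wall-crossing}
In this subsection $\eps=0$ and $\Phi_1$ is always nilpotent. This condition is preserved by subobjects, quotients, and extensions. A $0$-graded ADHM bundle is a direct sum of ADHM bundles, unframed in nonzero degrees, and $\nu^0$ is the product of their functions $\nu$. The contributions of $\End E$ to the index cancel, so
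\begin{equation}\label{eq:ind0}
\iota=\dim V\cdot\sum_k\sgn(k)\chi(E_k).
\end{equation}

Let $I=(\mu,\infty)$ or $[\mu,\infty)$. Let $\fM_I$ be the stack of unframed bundles with all Harder-Narasimhan slopes in $I$. Let $\fA_I$ be the stack of framed bundles whose nonzero unframed quotients all have slope in $I$. Let $\fS_I\subset\fA_I$ consist of the bundles with no nonzero unframed subbundle of slope in $I$. These conditions are open, by the usual argument with Quot schemes, and Lemma \ref{lmm:bound} applies to all three stacks. Define the series $A_I$ from $\fS_I$ in the same way as $A_{+\infty}$ was defined from the cyclic bundles.

\begin{prp}\label{prp:wc}
We have $A_{+\infty}\cdot B_I(s/y,T)=B_I(ys,T)\cdot A_I$.
\end{prp}
\begin{proof}
Proposition \ref{prp:filt}, applied to Harder-Narasimhan filtrations, shows that $B_I$ is the generating series of $\fM_I$. We compute the generating series of $\fA_I$, normalized like $A_{+\infty}$, in two ways.

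A framed bundle $E$ has a unique cyclic subbundle $E'$, the one generically generated by $\psi$. Every unframed quotient factors through $F=E/E'$. So $E\in\fA_I$ if and only if $F\in\fM_I$. Place $E'$ in degree $0$ and $F$ in degree $-1$. By Proposition \ref{prp:filt} and \eqref{eq:ind0} we get the left side, since $(-s)^{\chi(F)}(-y)^{-\chi(F)}=(s/y)^{\chi(F)}$.

On the other hand, $E\in\fA_I$ has a largest unframed subbundle. Let $F$ be the step of its Harder-Narasimhan filtration formed by the slopes in $I$. This is the unique unframed subbundle with $F\in\fM_I$ and $E/F\in\fS_I$. Conversely, every such extension lies in $\fA_I$. Indeed, a semistable unframed quotient of $E$ with slope outside $I$ would receive the zero map from $F$, and so it would be a quotient of $E/F$. Placing $F$ in degree $1$, we get the right side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By Proposition \ref{prp:wc} we have $A_I=A_{+\infty}C_I^{-1}$. Consider the duality
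$$(E,\Phi_1,\Phi_2,\psi,\phi)\mapsto(E^\vee\otimes K,\Phi_1^t,\Phi_2^t,-\phi^t,\psi^t).$$
It preserves $\nu$ by (S). It changes the sign of $\chi$ and exchanges unframed subbundles with unframed quotients. So it identifies $\fS_{>\mu}$ with $\fS_{\ge-\mu}$, and we get $A_{>\mu}(s)=A_{\ge-\mu}(s^{-1})$. In a given rank the powers of $s$ are bounded below on the left and bounded above on the right.
\end{proof}

\subsection{Solutions}
The following argument is that of \cite[\S5]{Moz}. We repeat it because we need it over $\Lambda'$ and for all $p$.

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $A'$ be the series \eqref{eq:H} and let $B'_\mu$ be the right side of \eqref{eq:B}, both over $\Lambda'$. The corresponding series $C'_I$ is
$$C'_I=\Exp\Big(\sum_{\chi/r\in I}\tH_r(1)\,b_\chi T^r\Big),\qquad b_\chi=\frac{y^\chi-y^{-\chi}}{\bL-1}s^\chi.$$
Let $D_I$ be the coefficient of $T^r$ in $\Log(A'/C_I')$. Summing the geometric series, we find
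$$D_{>0}=D_{\ge0}=\frac{t\,(\tH_r(t)-\tH_r(1))}{(1-t)(1-\bL t)}.$$
By Proposition \ref{prp:poly} this is a Laurent polynomial invariant under $t\mapsto1/\bL t$, that is, under $s\mapsto s^{-1}$. The differences $D_{>\mu}-D_{>0}$ and $D_{\ge-\mu}-D_{\ge0}$ are finite sums. They are exchanged by $s\mapsto s^{-1}$, because $b_\chi(s^{-1})=-b_{-\chi}(s)$. Hence $A'$ and $C'$ satisfy \eqref{eq:rec}. This identity involves only ring operations, so it remains true in $\cR$, where $A'=A_{+\infty}$ by part (1).

Equation \eqref{eq:rec} determines all $C_\eta$ from $A_{+\infty}$, by induction on the rank. Indeed, take $\mu<\chi/r$ and compare the coefficients of $s^\chi T^r$. The only coefficient of rank $r$ of the series $C_\eta$ that occurs is that of $s^\chi T^r$ on the left, since $-\chi/r<-\mu$. Therefore $C_\eta=C'_\eta$. For $\eta\ne0$ the series $C_\eta$ determines $B_\eta$, because $y^\chi-y^{-\chi}$ is invertible for $\chi\ne0$. So $B_\eta=B'_\eta$. Finally, tensoring with a line bundle of degree one gives $B_1(s,T)=B_0(s,sT)$, and the same holds for $B'$. So $B_0=B_0'$.
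\end{proof}

\subsection{Motives of Higgs moduli spaces}

\begin{proof}[Proof of Corollary \ref{crl:higgs}]
In an unframed bundle, $\Phi_1$ is a morphism of $L$-twisted Higgs bundles $(E,\Phi_2)\to(E,\Phi_2)\otimes L_1$. As $\deg L_1=-p\le0$, it preserves the Harder-Narasimhan filtration of $(E,\Phi_2)$. So the unframed bundle is semistable if and only if $(E,\Phi_2)$ is.

Let $p>0$. Then semistability forces $\Phi_1=0$. So $\fM_\gamma$ is the stack of semistable Higgs bundles, and by \eqref{eq:df} the section $\partial u$ is transverse along it. Its dimension is $r^2\deg L$, and Lemma \ref{lmm:elim} gives $\nu=(-y)^{-r^2\deg L}$. Hence for any $r$ and $d$ the coefficient of $s^\chi T^r$ in $B_\mu$ is $(-1)^{pr}\bL^{-N}[\fM_\gamma]$.

Let $L=K$ and let $r,d$ be coprime. Then $\Phi_1$ is a nilpotent endomorphism of a stable Higgs bundle, so again $\Phi_1=0$. Split $\cW$ into its traceless part and the constant summand $K$. The latter contributes a factor $H^0(K)\oplus H^1(K)^\vee$ to the chart, on which $f$ does not depend. For the former the section $\partial u$ is transverse, since a stable Higgs bundle has no nonzero traceless endomorphism. So $\nu=(-y)^{-n}$, where
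$$n=(g-1)r^2+(g-1)(r^2-1)+g+1=2N.$$
The coefficient of $s^\chi T^r$ in $B_\mu$ is therefore $\bL^{-N}[\fM_\gamma]$.

For coprime $r,d$ there is a universal family, so $[\fM_\gamma]=[\cM(L,r,d)]/(\bL-1)$. The corresponding coefficient in \eqref{eq:B} is $(-1)^{pr}H_r(1)/(\bL-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crl:chow}]
Hoskins and Pepin Lehalleur \cite{HP1,HP2} proved that the Voevodsky motive of $\cM(L,r,d)$ is a direct summand of the motive of a power of $X$. By Poincar\'e duality, $M^c$ is a Chow motive in the rigid tensor category generated by $X$. Compactly supported motives define a ring homomorphism from $K_0(\Var_\bC)$ to the Grothendieck ring of Chow motives \cite{Bon}. By Corollary \ref{crl:higgs}, the class $[M^c]+[P_-(X)]-[P_+(X)]$ is annihilated by a product of elements $\bL^n-1$.

The category of numerical motives is semisimple \cite{Jan}. The simple summands that occur here have a weight, so their Tate twists are pairwise non-isomorphic. Hence the above class is numerically zero, and the two motives in the statement are numerically isomorphic. Both are finite-dimensional in the sense of Kimura, so the isomorphism lifts to Chow motives \cite{Kim}.
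\end{proof}

\section{Examples}
\subsection{Rank one}\label{sec:rank1}
The cyclic bundles of rank one and degree $d$ form the smooth variety $S^dX\times H^0(L_1)\times H^0(L_2)$, on which $\nu$ is the constant $(-y)^{-\dim}$. The integral over the locus $\Phi_1=0$ is $(-y)^{g-1+p-d}[S^dX]$. So the coefficient of $T$ in $A_{+\infty}$ is $(-1)^pt^{1-g}Z_X(t)=\cH_{(1)}(t)$, as it should be. Without the nilpotency condition it would be multiplied by $\bL^{h^1(L)}$. This factor equals $\bL$ for $L=K$, and for $0\le\deg L\le2g-2$ it is not determined by $p$.

For $p>0$ we have $\cM(L,1,d)=\operatorname{Pic}^dX\times H^0(L)$. Its class is $\bL^{g-1+p}H_1(1)$, in agreement with the exponent $N$.

\subsection{\texorpdfstring{$g=0$}{g=0}}
For $L=O(-1)$ we have $p=1$. The Cauchy identity for Macdonald polynomials turns Theorem \ref{main}(1) into
$$A_{+\infty}=\prod_{i,j\ge0}(1-\bL^it^{i+j+1}T).$$
Up to conventions, this is the formula of \cite{MMNS} for the resolved conifold. For $L=O(2)$ we have $p=4$, and the values of $H_r(1)$ computed in \cite[\S6]{Moz} give
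$$[\cM(L,2,1)]=\bL^8(\bL+1),\qquad[\cM(L,3,1)]=\bL^{15}(\bL^4+\bL^3+3\bL^2+4\bL+3).$$
The degrees $9$ and $19$ are the dimensions $r^2\deg L+1$.

\end{document}
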